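\documentclass[12pt, a4paper, oneside]{amsart}
\usepackage{amsmath, amsthm, amssymb, geometry, hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand\B{\mathbb{B}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\oD}{\overline{D}}
\newcommand{\hD}{\widehat{D}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The Oka principle for proper holomorphic maps}
\author{Claude}
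\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that proper holomorphic maps from a Stein manifold $X$ to a Stein manifold $Y$ with the density property satisfy the parametric Oka principle whenever $\dim X<\dim Y$.
In particular, every continuous map $X\to Y$ is homotopic to a proper holomorphic map.
The dimension bound is optimal.
For general $Y$, even the existence of a proper holomorphic map was known only for $2\dim X\leq\dim Y$.
We also prove that a strongly pseudoconvex domain of dimension $n$ maps properly into every Stein manifold of dimension greater than $n$.
As an application, every Stein manifold of dimension $n$ admits a proper pluriharmonic map to $\R^{n+1}$.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the Oka principle for proper holomorphic maps in the optimal range of dimensions.
It removes the restriction $2\dim X\leq\dim Y$ from the existence theorems for proper holomorphic maps $X\to Y$ into Stein manifolds with the density property \cite{AFRW,F19}, and from those for maps of strongly pseudoconvex domains into arbitrary Stein manifolds \cite{Dor95,DF}.

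By the classical work of Remmert, Narasimhan \cite{Narasimhan} and Bishop \cite{Bishop}, every Stein manifold of dimension $n$ admits a proper holomorphic map to $\C^{n+1}$.
L{\o}w \cite{Low} and Forstneri\v{c} \cite{F86} mapped strongly pseudoconvex domains properly into balls of large dimension, and codimension one was reached for balls and polydiscs by Stens{\o}nes \cite{Stensones}, Hakim \cite{Hakim} and Dor \cite{Dor90}.
Their method is to push the image of the boundary through the level sets of a strongly plurisubharmonic exhaustion function.
For a general Stein target of dimension $m$, one must also pass the critical points of this function.
The core of the handle at a critical point has real dimension up to $m$, while the boundary has real dimension $2n-1$, so general position separates them only if $2n\leq m$.
Accordingly, the theorems of Dor \cite{Dor95} and of Drinovec Drnov\v{s}ek and Forstneri\v{c} \cite[Theorem 1.1]{DF} assume either that $2n\leq m$ or that the critical points are suitably restricted.

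If the source is an arbitrary Stein manifold, the target must also be flexible.
Following Varolin \cite{Varolin}, a complex manifold has the \emph{density property} if its $\C$-complete holomorphic vector fields generate a dense Lie subalgebra of the algebra of all holomorphic vector fields.
Examples include $\C^{m}$ for $m>1$ \cite{AL} and all connected linear algebraic groups other than $\C$ and the tori \cite[Theorem 3]{KK}.
For Stein targets with this property, Andrist, Forstneri\v{c}, Ritter and Wold \cite{AFRW} constructed proper embeddings when $2n<m$, and Forstneri\v{c} \cite{F19} constructed proper immersions when $2n=m$.
Kusakabe \cite{K24} proved that the complement of every compact holomorphically convex set in such a manifold is Oka.
His theorem allows one to enlarge the domain of a map without re-entering a given compact set.
It does not move the boundary any further out, and so it leaves the range $n<m<2n$ open.

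We fix some conventions.
Complex manifolds are connected and of positive dimension, and $\Op K$ denotes some open neighborhood of $K$.
Throughout, $P$ is the closed unit ball in $\R^{k}$ $(k\geq0)$ and $Q$ is its boundary; if $k=0$, then $P$ is a point and $Q$ is empty.
A map $F$ is \emph{holomorphic on $P'\times U$}, where $P'\subset P$, if $F(p,\cdot)$ is holomorphic on $U$ for every $p\in P'$.

The main result is as follows.

\begin{theorem}
\label{theorem:main}
Let $X$ be a Stein manifold and $Y$ be a Stein manifold with the density property such that $\dim X<\dim Y$.
Let $K\subset X$ and $L\subset Y$ be compact holomorphically convex sets, possibly empty.
Assume that $F_{0}:P\times X\to Y$ is a proper continuous map which is holomorphic on $Q\times X$ and on $P\times\Op K$, and that $F_{0}(P\times(X\setminus K^{\circ}))\subset Y\setminus L$.
Then there is a homotopy $F_{t}$ $(t\in[0,1])$, proper as a map $[0,1]\times P\times X\to Y$, such that
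\begin{enumerate}
\item $F_{t}=F_{0}$ on $Q\times X$,
\item $F_{t}$ is as close as desired to $F_{0}$ on $P\times K$, uniformly in $t$,
\item $F_{t}(P\times(X\setminus K^{\circ}))\subset Y\setminus L$, and
\item $F_{1}$ is holomorphic on $P\times X$.
\end{enumerate}
\end{theorem}

The theorem fails in equal dimensions: the ball $\B^{n}$ is homeomorphic to $\C^{n}$, but by Liouville's theorem it has no proper holomorphic map to $\C^{n}$.

Give the set of proper maps $X\to Y$ the compact-open topology of their extensions to the one-point compactifications.
A continuous family parametrized by $P$ is then the same as a proper continuous map $P\times X\to Y$.
Taking $K$ and $L$ empty, we obtain the following.

\begin{corollary}
\label{corollary:weak}
For $X$ and $Y$ as in Theorem \ref{theorem:main}, the inclusion of the space of proper holomorphic maps $X\to Y$ into the space of proper continuous maps is a weak homotopy equivalence.
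\end{corollary}

To our knowledge this is new even for $Y=\C^{m}$; see \cite{AF,DK} for constructions of families of proper maps from Riemann surfaces.
Since there is no topological obstruction to making a single map proper, we also obtain an existence theorem.

\begin{corollary}
\label{corollary:existence}
Let $X$, $Y$, $K$ and $L$ be as in Theorem \ref{theorem:main}.
Let $f:X\to Y$ be a continuous map which is holomorphic on $\Op K$ and satisfies $\overline{f(X)}\cap L=\emptyset$.
Then $f$ is homotopic to a proper holomorphic map $X\to Y$ which omits $L$ and approximates $f$ uniformly on $K$.
\end{corollary}

For example, if $m=\dim Y>1$, then $Y$ contains a closed hypersurface which is a proper image of $\C^{m-1}$ and is disjoint from $L$.
For $Y=\C^{m}$, Forstneri\v{c} and Ritter \cite{FR} constructed proper maps avoiding $L$ when $L$ is convex or $2\dim X\leq m$.

The central step of the proof (Theorem \ref{theorem:boundary}) uses no flexibility of the target.
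It gives our second main result.
Here and below, a strongly pseudoconvex domain is relatively compact in a Stein manifold and has smooth boundary.

\begin{theorem}
\label{theorem:domain}
Let $D$ be a strongly pseudoconvex domain and $Y$ be any Stein manifold with $\dim D<\dim Y$.
Then every continuous map $f:\oD\to Y$ which is holomorphic on $D$ can be approximated uniformly on compact subsets of $D$ by proper holomorphic maps $D\to Y$ homotopic to $f|_{D}$.
In particular, $\B^{n}$ admits a proper holomorphic map into every Stein manifold of dimension $n+1$.
\end{theorem}

The next corollary is a proper version of Grauert's Oka principle for maps into linear groups.
Its second assertion improves the dimension $2n$ obtained in \cite{AFRW}.

\begin{corollary}
\label{corollary:group}
Let $X$ be a Stein manifold of dimension $n$.
Every continuous map from $X$ to a connected complex linear algebraic group of dimension greater than $n$ is homotopic to a proper holomorphic map.
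Moreover, $X$ admits a proper pluriharmonic map to $\R^{n+1}$.
\end{corollary}

Two observations allow us to pass the critical points.
First, all the pushing can be done with maps which are only uniformly close to holomorphic ones, and the error need be corrected only once, at the end.
We may therefore use perturbations which separate the boundary from a core by much less than this error.
Second, if $m>n$, a homotopy which moves the boundary off a core has to be carried out only over a subset of codimension $n$ of the boundary.
After a small perturbation, such a subset behaves like a peak set, and a peak function carries out the homotopy almost holomorphically.

Section \ref{section:oka} deduces an extension lemma from Kusakabe's theorem, and Section \ref{section:almost} constructs the almost holomorphic functions we need.
Theorem \ref{theorem:main} is proved in Section \ref{section:proof}.
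The remaining results are proved in Section \ref{section:application}.

\section{Complements of holomorphically convex sets}
\label{section:oka}

We use the relative form of Kusakabe's theorem in the following special case.
It combines \cite[Example 3.2 and Theorem 4.2]{K24} with the parametric form of the Oka property for submersions \cite[Theorem 1.3 and Corollary 5.5]{K21}.

\begin{theorem}[Kusakabe]
\label{theorem:Kusakabe}
Let $X$ be a Stein manifold and $Y$ be a Stein manifold with the density property.
Let $S\subset X\times Y$ be a closed set which is proper over $X$ and contains the holomorphic hull of each of its compact subsets.
Let $K\subset X$ be a compact $\cO(X)$-convex set, and $F_{0}:P\times X\to Y$ be a continuous map, holomorphic on $Q\times X$ and on $P\times\Op K$, such that the graph of each $F_{0}(p,\cdot)$ avoids $S$.
Then there is a homotopy $F_{t}$ of maps whose graphs avoid $S$, fixed on $Q\times X$ and as close as desired to $F_{0}$ on $P\times K$, such that $F_{1}$ is holomorphic on $P\times X$.
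\end{theorem}

We want to avoid a set of the form $(X\setminus K^{\circ})\times L$, which need not be holomorphically convex.
We therefore enlarge $K$ one face at a time.

\begin{lemma}
\label{lemma:extension}
Let $X$ and $Y$ be as in Theorem \ref{theorem:Kusakabe}, and let $K\subset X$ and $L\subset Y$ be compact holomorphically convex sets.
Let $F_{0}:P\times X\to Y$ be a continuous map, holomorphic on $Q\times X$ and on $P\times\Op K$, with $F_{0}(P\times(X\setminus K^{\circ}))\subset Y\setminus L$.
Then for every compact set $K'\subset X$ there is a homotopy $F_{t}$ which satisfies (1)--(3) of Theorem \ref{theorem:main} and such that $F_{1}$ is holomorphic on $P\times\Op K'$.
\end{lemma}

\begin{proof}
Choose $h_{1},\ldots,h_{l}\in\cO(X)$ such that $\max_{i}\re h_{i}$ is an exhaustion function, is negative on $K$, and is positive outside an open neighborhood $U_{0}$ of $K$ with $F_{0}$ holomorphic on $P\times U_{0}$.
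To do so, start with the functions $\pm z_{i}-R$ and $\pm\sqrt{-1}z_{i}-R$, where $z$ is a proper embedding of $X$ and $R$ is large, and add finitely many functions separating $K$ from points outside $U_{0}$.
Take $T>0$ with $\max_{i}\re h_{i}\leq T$ on $K'$, and set
\begin{align*}
C_{j}=\{\re h_{i}\leq T\text{ for }i\leq j,\ \re h_{i}\leq0\text{ for }i>j\}\quad(j=0,\ldots,l).
\end{align*}
These sets are compact and $\cO(X)$-convex, and $K\subset C_{0}\subset U_{0}$ and $K'\subset C_{l}$.
By induction, it is enough to assume that $F_{0}$ is holomorphic on $P\times\Op C_{j-1}$ and to make it holomorphic on $P\times\Op C_{j}$.

The set $B=\{\re h_{j}\geq0\}$ is disjoint from $K$, and $C_{j}\subset C_{j-1}\cup B$.
Theorem \ref{theorem:Kusakabe} applies to $S=B\times L$ and $C_{j-1}$ and gives a homotopy $F_{t}$.
If the approximation on $C_{j-1}$ is close, then all $F_{t}$ omit $L$ on $P\times(C_{j}\setminus K^{\circ})$.
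By compactness, they omit $L$ on $P\times(U\setminus K^{\circ})$ for some neighborhood $U$ of $C_{j}$.
Let $\chi:X\to[0,1]$ be continuous, supported in $U$ and equal to $1$ near $C_{j}$.
Then $(p,x)\mapsto F_{t\chi(x)}(p,x)$ is the required homotopy.
\end{proof}

\begin{remark}
\label{remark:basic}
For $k=0$, the conclusion of Lemma \ref{lemma:extension} holds for any complex manifold $Y$ such that $Y\setminus L$ is an Oka domain, even with $F_{1}$ holomorphic on $X$.
This is \cite[Theorem 1.3]{F23}.
\end{remark}

\section{Almost holomorphic functions}
\label{section:almost}

In this section $D$ is a strongly pseudoconvex domain of dimension $n$.
We allow it to have finitely many components.
Let $A(D)$ be the algebra of continuous functions on $\oD$ which are holomorphic on $D$, with the supremum norm.
Fix a compact set $D_{0}\subset D$ with interior points in every component of $D$.

\begin{definition}
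For a continuous map $u:P\times\oD\to\C^{M}$, set
\begin{align*}
\dft(u)=\sup_{p\in P}\dist\left(u(p,\cdot),A(D)^{M}\right),\qquad[u]=\dft(u)+\sup_{P\times D_{0}}|u|.
\end{align*}
We call $\dft(u)$ the \emph{defect} of $u$.
\end{definition}

Both expressions are seminorms, and $[u]\leq2\sup|u|$.
The first lemma is a form of the tightness of $A(D)$, studied by Cole and Gamelin \cite{CG}.
Note that $\Phi$ is only continuous in the variable $x\in\oD$.

\begin{lemma}
\label{lemma:tight}
Let $\Delta\subset\C^{l}$ be a compact set containing $0$.
Let $\Phi:P\times\oD\times\Delta\to\C^{M}$ be a continuous map such that each $\Phi(p,x,\cdot)$ is a uniform limit of holomorphic polynomials on $\Delta$.
If $u_{\nu}:P\times\oD\to\Delta$ are continuous maps with $[u_{\nu}]\to0$, then
\begin{align*}
\left[\Phi(\cdot,u_{\nu}(\cdot))-\Phi(\cdot,0)\right]\to0.
\end{align*}
\end{lemma}

\begin{proof}
A partition of unity shows that $\Phi(p,x,t)-\Phi(p,x,0)$ is a uniform limit of finite sums $\sum_{|\alpha|\geq1}c_{\alpha}(p,x)t^{\alpha}$ with continuous coefficients.
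It therefore suffices to show that $\dft(cu_{\nu}^{\alpha})\to0$ for a continuous function $c$ and $|\alpha|\geq1$.

Suppose not.
Passing to a subsequence, we find $p_{\nu}\to p$ in $P$ such that $(cu_{\nu}^{\alpha})(p_{\nu},\cdot)$ stays at distance at least $\varepsilon>0$ from $A(D)$.
Choose $v_{\nu}\in A(D)$ with $\|v_{\nu}-u_{\nu}^{\alpha}(p_{\nu},\cdot)\|\to0$.
The sequence $v_{\nu}$ is bounded and tends to $0$ on $D_{0}$, hence pointwise on $D$ by Vitali's theorem.
If $\tilde c$ is a smooth function close to $c(p,\cdot)$, then $\dist(\tilde cv_{\nu},A(D))\geq\varepsilon/2$ for large $\nu$.

On $D$, the equation $\bar\partial w=\omega$ for a bounded smooth $\bar\partial$-closed $(0,1)$-form $\omega$ has a solution whose H\"older norm of exponent $1/4$ is at most a constant times $\sup|\omega|$ \cite{Kerzman}.
Let $w_{\nu}$ be such a solution for $\omega=v_{\nu}\bar\partial\tilde c$.
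A subsequence of $w_{\nu}$ converges uniformly on $\oD$ to a function $w$, and $\bar\partial w=0$ by dominated convergence.
The functions $\tilde cv_{\nu}-w_{\nu}+w$ belong to $A(D)$, and their distance from $\tilde cv_{\nu}$ tends to $0$ along the subsequence.
This is a contradiction.
\end{proof}

The hypothesis on $\Phi$ holds if $\Delta$ is a closed ball and $\Phi$ is holomorphic in its interior.
It also holds for \emph{every} continuous $\Phi$ if $\Delta\subset\R^{l}$.

The next lemma provides oscillating maps with exactly $n$ components and no zeros on the boundary $bD$.
Sums of peak functions of this kind appear in \cite{Low,F86}.
The idea of obtaining a uniform lower bound by local perturbations is due to Donaldson \cite{Donaldson}; see Giroux and Pardon \cite{GP} for Stein domains.
Since we need no transversality, a short probabilistic argument suffices.
We use the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}: if each of finitely many events has probability at most $p$ and is mutually independent of all but at most $d$ of the others, and if $ep(d+1)\leq1$, then with positive probability none of them occurs.

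\begin{lemma}
\label{lemma:oscillation}
There are $\eta>0$ and a sequence $g_{\nu}\in A(D)^{n}$ such that $|g_{\nu}|\leq1$ on $\oD$, $|g_{\nu}|\geq\eta$ on $bD$, and $g_{\nu}\to0$ locally uniformly on $D$.
\end{lemma}

\begin{proof}
We may assume that $D$ is connected.
By Forn{\ae}ss's theorem \cite[Theorem 9]{Fornaess}, a neighborhood of $\oD$ embeds holomorphically in some $\C^{N}$ so that $D$ lies in a smoothly bounded strongly convex domain and $bD$ lies in its boundary.
Let $\bn_{a}$ be the outward unit normal of the convex domain at $a\in bD$.
Below, $c$ and $C$ denote positive constants depending only on these data.

For $\nu\in\N$, put $d(x,x')=\sqrt{\nu}\,|x-x'|$.
Let $\Lambda\subset bD$ be a maximal set whose points have mutual $d$-distances at least $1$.
The sets $B_{a}=\{x\in bD:d(x,a)\leq1\}$ $(a\in\Lambda)$ cover $bD$, and a $d$-ball of radius $R$ in $\C^{N}$ contains at most $(2R+1)^{2N}$ points of $\Lambda$.
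By strong convexity, the functions $\sigma_{a}(x)=\exp(\nu\langle x-a,\bn_{a}\rangle)$ satisfy
\begin{align*}
|\sigma_{a}(x)|\leq e^{-c\,d(x,a)^{2}}\ \text{on }\oD,\qquad|\sigma_{a}|\geq1/C\ \text{on }B_{a}.
\end{align*}
Consider $g=\sum_{a\in\Lambda}w_{a}\sigma_{a}$, where the $w_{a}$ lie in the unit ball of $\C^{n}$.
For every choice of the $w_{a}$, we have $|g|\leq C$ on $\oD$, and $g\to0$ locally uniformly on $D$ as $\nu\to\infty$.
It remains to choose the $w_{a}$ so that $|g|$ has a positive lower bound on $bD$ which is independent of $\nu$.

For $R\geq1$ and $a\in\Lambda$, define on $B_{a}$
\begin{align*}
G_{a}=\sum_{b\in\Lambda,\ d(a,b)\leq R}w_{b}\,\frac{\sigma_{b}}{\sigma_{a}},\qquad\text{so that}\qquad\left|\frac{g}{\sigma_{a}}-G_{a}\right|\leq Ce^{-cR^{2}/2}.
\end{align*}
The exponents of $\sigma_{b}/\sigma_{a}$ at two points $x,x'\in B_{a}$ differ by $\nu\langle x-x',\bn_{b}-\bn_{a}\rangle$, whose modulus is at most $C\,d(x,x')\,d(a,b)$.
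Using $|e^{u}-e^{v}|\leq|u-v|\max\{|e^{u}|,|e^{v}|\}$ and summing over $b$, we see that $G_{a}$ is $C$-Lipschitz on $B_{a}$ with respect to $d$.

Let the $w_{a}$ be independent and uniformly distributed in the unit ball.
Put $\theta=R^{-2N-1}$, and let $\mathcal{E}_{a}$ be the event that $\min_{B_{a}}|G_{a}|\leq\theta$.
Since $bD$ is a compact manifold of dimension $2n-1$, the set $B_{a}$ has a subset of at most $C\theta^{1-2n}$ points which is $\theta$-dense with respect to $d$.
If $\mathcal{E}_{a}$ occurs, then $|G_{a}(x)|\leq C\theta$ at one of these points.
For each fixed $x$ this has probability at most $C\theta^{2n}$, because $G_{a}(x)-w_{a}$ is independent of $w_{a}$.
Hence $\mathcal{E}_{a}$ has probability at most $C\theta$.
It is mutually independent of the events $\mathcal{E}_{b}$ with $d(a,b)>2R$, and there are at most $(4R+1)^{2N}$ other indices $b$.

Fix $R$, independently of $\nu$, so large that the local lemma applies and $Ce^{-cR^{2}/2}\leq\theta/2$.
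For suitable $w_{a}$ we then have $|g/\sigma_{a}|\geq\theta/2$ on every $B_{a}$, and so $|g|\geq\theta/(2C)$ on $bD$.
Dividing $g$ by a constant completes the proof.
\end{proof}

We regard $g_{\nu}$ as a map on $P\times\oD$ which does not depend on $p$.
Then $[g_{\nu}]\to0$.

Set $Z=P\times bD$ and fix a metric on $Z$.
A compact set $A\subset Z\setminus(Q\times bD)$ will be called \emph{thin} if it is a finite union of compact sets, each of which lies in $\{u=0\}$ for some topological chart $(u,v):U\to\R^{n}\times\R^{k+n-1}$ of $Z\setminus(Q\times bD)$.
For instance, a compact subpolyhedron of codimension at least $n$ in the interior of $Z$ is thin.

The following lemma is motivated by the classical fact that complex tangential submanifolds of $bD$, whose dimension can be as large as $n-1$, carry peak functions (see \cite[Chapter 10]{Rudin}).
Its proof does not use this fact.

\begin{lemma}
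\label{lemma:peak}
Let $A\subset Z$ be thin and $\varepsilon>0$.
Then there are a homotopy $h_{t}:Z\to Z$ with $h_{0}=\id$ and a continuous function $\psi:P\times\oD\to[0,1]$ such that
\begin{enumerate}
\item each $h_{t}$ is $\varepsilon$-close to the identity and equals the identity on $Q\times bD$,
\item $\psi=0$ on $Q\times\oD$ and $[\psi]<\varepsilon$, and
\item $\psi=1$ on $h_{1}^{-1}(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=A_{1}\cup\cdots\cup A_{l}$ as in the definition of thinness.
We shall change the identity map of $Z$ by finitely many arbitrarily small homotopies, fixed on $Q\times bD$.
By compactness, an inclusion of $h^{-1}(A_{i})$ in an open set persists under sufficiently small changes of $h$.

\emph{Step 1.}
Let $h:Z\to Z$ be continuous and equal to the identity on $Q\times bD$.
Fix $i$ and a continuous function $c$ on $P\times\oD$.
We claim that an arbitrarily small homotopy deforms $h$ to a map $h'$ for which there is a continuous function $w$ on $P\times\oD$ with
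\begin{align*}
|w|\leq3,\qquad\re w\geq\eta^{2}\ \text{on }h'^{-1}(A_{i}),\qquad[cw]\ \text{arbitrarily small}.
\end{align*}
Let $(u,v):U\to\R^{n}\times\R^{k+n-1}$ be the chart associated with $A_{i}$.
Choose a continuous function $\chi:Z\to[0,1]$ with compact support in $U$ which equals $1$ near $A_{i}$.
For small $r>0$, define $h'$ in this chart by
\begin{align*}
h'(z)=h(z)-r\chi(h(z))\,(\im g_{\nu}(z),0),
\end{align*}
and put $h'(z)=h(z)$ if $h(z)\notin U$.
Letting $r$ decrease to $0$ gives the homotopy.
If $r$ is small and $h'(z)\in A_{i}$, then $\chi(h(z))=1$ and $u(h(z))=r\im g_{\nu}(z)$.

Fix such an $r$.
By the Tietze theorem, there is a continuous map $\gamma:P\times\oD\to\R^{n}$ with $|\gamma|\leq1$ which equals $u\circ h/r$ on the compact set $\{z\in Z:\chi(h(z))=1,\ |u(h(z))|\leq r\}$.
This map does not depend on $\nu$.
With the dot denoting the complex bilinear scalar product, set
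\begin{align*}
w=g_{\nu}\cdot g_{\nu}-2\sqrt{-1}\,\gamma\cdot g_{\nu}.
\end{align*}
Then $|w|\leq3$, and $[cw]\to0$ as $\nu\to\infty$ by Lemma \ref{lemma:tight}.
On $h'^{-1}(A_{i})$ we have $\gamma=\im g_{\nu}$, and hence $w=|\re g_{\nu}|^{2}+|\im g_{\nu}|^{2}\geq\eta^{2}$.
This proves the claim.

\emph{Step 2.}
Fix $i$ and a large integer $J$, and put $\mu=\log(1+\eta^{2}/6)$.
Starting from $\varphi_{0}=1$, apply Step 1 successively for $j=0,\ldots,J-1$ with $c=\re\varphi_{j}$, obtaining $w_{j}$, and set
\begin{align*}
\varphi_{j+1}=\varphi_{j}+\frac{1}{6}(\re\varphi_{j})\,w_{j}.
\end{align*}
Then $\re\varphi_{j}\geq2^{-j}$ and $|\varphi_{j}|\leq2^{j}$ everywhere.
If each change of $h$ is small enough, induction gives $\re\varphi_{j}>e^{j\mu}/2$ on the preimage of $A_{i}$ under the current map $h$.
We can also make $[\varphi_{J}-1]$ arbitrarily small.

The function $\varphi_{J}$ takes values in a compact convex subset of the right half-plane which depends only on $J$.
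By Runge's theorem and Lemma \ref{lemma:tight}, we may therefore assume that $[\log\varphi_{J}]<1$.
Since $|\arg\varphi_{J}|<\pi/2$, the real function $\xi_{i}=J^{-1}\log|\varphi_{J}|$ satisfies
\begin{align*}
|\xi_{i}|\leq1,\qquad[\xi_{i}]\leq\frac{1+\pi}{J},\qquad\xi_{i}>\frac{\mu}{2}\ \text{on }h^{-1}(A_{i}),
\end{align*}
the last inequality holding when $J$ is large.

\emph{Step 3.}
Carry out Step 2 for $i=1,\ldots,l$ in turn, with homotopies so small that the strict inequalities already obtained persist.
Let $h_{t}$ be the concatenation of all these homotopies.
Fix in advance a continuous function $\chi_{0}:P\to[0,1]$ which vanishes on $Q$ and equals $1$ near the projection of $A$.
Set
\begin{align*}
\psi=\chi_{0}\min\left\{1,\max\left\{0,2\xi_{1}/\mu,\ldots,2\xi_{l}/\mu\right\}\right\}.
\end{align*}
If $h_{t}$ is close to the identity, then $\psi=1$ on $h_{1}^{-1}(A)$.
Lemma \ref{lemma:tight} with $\Delta=[-1,1]^{l}$ shows that $[\psi]<\varepsilon$ for large $J$.
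\end{proof}

\section{Proof of Theorem \ref{theorem:main}}
\label{section:proof}

Let $Y$ be a Stein manifold of dimension $m$.
We embed it as a closed submanifold of some $\C^{M}$, measure distances there, and fix a holomorphic retraction $\pi$ from a neighborhood of $Y$ onto $Y$.

Call a strongly plurisubharmonic exhaustion function $\rho$ on $Y$ \emph{adapted} if it is a Morse function whose critical points lie on distinct levels, and if near each critical point there are holomorphic coordinates $x+\sqrt{-1}y$, with $x=(x',x'')\in\R^{d}\times\R^{m-d}$, in which
\begin{align}
\label{equation:normal}
\rho=v+q-|x'|^{2},\qquad q=|x''|^{2}+\sum_{j=1}^{m}\lambda_{j}y_{j}^{2}.
\end{align}
Here $v$ is the critical value, all $\lambda_{j}$ are positive, and $\lambda_{j}>1$ for $j\leq d$.
If $L$ is a compact $\cO(Y)$-convex set and $C$ is a closed set disjoint from $L$, there is an adapted $\rho$, with regular value $0$, which is negative on $L$ and positive on $C$.
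Its sublevel sets $\{\rho\leq c\}$ are $\cO(Y)$-convex.
For these standard facts, see \cite[\S\S5.1--5.2]{Hormander} and \cite[Chapter 3]{F17}.

Given a strongly pseudoconvex domain $D$, attach the collar $V=bD\times[0,1]$ to $\oD$ along $bD=bD\times\{0\}$, and put
\begin{align*}
\hD=\oD\cup V,\qquad\Sigma=(Q\times\hD)\cup(P\times bD\times\{1\}).
\end{align*}
The collar records a homotopy of the boundary values.
The following theorem says that if this homotopy ends above a given level, then the boundary can be moved above that level holomorphically.

\begin{theorem}
\label{theorem:boundary}
Let $D$ be a strongly pseudoconvex domain of dimension $n$, and $Y$ be a Stein manifold of dimension $m>n$ with an adapted function $\rho$.
Let $K\subset D$ be compact and $a<b$.
Assume that $F:P\times\hD\to Y$ is continuous, holomorphic on $P\times D$, and satisfies
\begin{enumerate}[\rm(i)]
\item $\rho\circ F>a$ on $P\times(\hD\setminus K^{\circ})$, and
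\item $\rho\circ F>b$ on $\Sigma\cap(P\times V)$.
\end{enumerate}
Then there is a homotopy $F_{t}$ with $F_{0}=F$, fixed on $\Sigma$ and as close as desired to $F$ on $P\times K$, such that every $F_{t}$ satisfies {\rm(i)}, $F_{1}$ is holomorphic on $P\times D$, and $\rho\circ F_{1}>b$ on $P\times V$.
\end{theorem}

We keep these assumptions until the theorem is proved.
Choose $a'\in(a,b)$ and a regular value $b'>b$ such that (i) and (ii) hold with $a'$ and $b'$.
Choose $b''>b'$ with $\rho\circ F<b''$.
A continuous map $G:P\times\hD\to\{\rho<b''\}$ is \emph{admissible} if $G=F$ on $\Sigma$ and $\rho\circ G>a'$ on $P\times(\hD\setminus K^{\circ})$.
It need not be holomorphic anywhere.
We write $\dft(G)$ for the defect of its restriction to $P\times\oD$.

\begin{definition}
For open sets $\Omega,\Omega'\subset Y$, we write $\Omega\leadsto\Omega'$ if the following holds.
For every admissible $G$ with $G(P\times V)\subset\Omega$ and every $\varepsilon>0$, there is a homotopy of admissible maps $G_{t}$ with $G_{0}=G$ such that
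\begin{align*}
|G_{t}-G|<\varepsilon\ \text{on }P\times K,\qquad\dft(G_{1})<\dft(G)+\varepsilon,\qquad G_{1}(P\times V)\subset\Omega'.
\end{align*}
\end{definition}

This relation is transitive, and it holds whenever $\Omega\subset\Omega'$.
We first treat noncritical levels.
As in \cite{Hakim,Dor90,DF}, the boundary is pushed along the complex hypersurfaces defined by the Levi polynomial.

\begin{lemma}
\label{lemma:noncritical}
Let $\tau\geq\rho$ be a continuous function on $Y$, and let $\alpha<\beta\leq b'$ satisfy $\{\tau>\alpha\}\subset\{\rho>a'\}$.
Assume that $\tau$ is smooth, strongly plurisubharmonic and without critical points near $\{\alpha<\tau\leq\beta\}$.
Then $\{\tau>\alpha\}\leadsto\{\tau>\beta\}$.
\end{lemma}

\begin{proof}
Let $G$ be admissible with $\tau\circ G>\alpha$ on $P\times V$.
Choose $\alpha'\in(\alpha,\beta)$ with $\tau\circ G>\alpha'$ there.
The set $S=\{\alpha'\leq\tau\leq\beta\}$ is compact.
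Take a relatively compact neighborhood $S'$ of $S$ in $\{\tau>\alpha\}\cap\{\rho<b''\}$ such that $\tau$ is smooth, strongly plurisubharmonic and without critical points near $\overline{S'}$.

For $y\in S'$, let $H_{y}=\ker\partial\tau_{y}\subset T_{y}Y\subset\C^{M}$.
Choose $N_{y}\in T_{y}Y$, continuous and bounded in $y$, with $\partial\tau_{y}(N_{y})=1$.
Let $2\re\omega_{y}$ be the pluriharmonic quadratic term in the Taylor expansion of $\tau\circ\pi$ at $y$, where $\omega_{y}$ is a holomorphic quadratic form.
For small $v\in H_{y}$, set
\begin{align*}
\kappa_{y}(v)=\pi\left(y+v-\omega_{y}(v)N_{y}\right).
\end{align*}
This is holomorphic in $v$.
By Taylor's formula, $\tau(\kappa_{y}(v))-\tau(y)$ equals the Levi form of $\tau$ at $v$ up to $O(|v|^{3})$.
Thus there are $c,C>0$ such that, for all $y\in S'$ and small $v$,
\begin{align*}
\tau(\kappa_{y}(v))\geq\tau(y)+c|v|^{2},\qquad|\kappa_{y}(v)-y|\leq C|v|.
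\end{align*}

Since $\dim H_{y}=m-1\geq n$, we can find open sets $U_{i}'\Subset U_{i}\Subset S'$ $(i=1,\ldots,l)$ such that the $U_{i}'$ cover $S$, together with continuous families of linear isometric embeddings $I_{i,y}:\C^{n}\to H_{y}$ $(y\in U_{i})$.
Let $\chi_{i}:Y\to[0,1]$ be continuous, compactly supported in $U_{i}$, and equal to $1$ near $\overline{U_{i}'}$.
For $\zeta\in\C^{n}$ with $|\zeta|\leq1$, define
\begin{align*}
\Psi_{i}(y,\zeta)=\kappa_{y}\left(r\chi_{i}(y)I_{i,y}\zeta\right)\ \text{ if }y\in U_{i},\qquad\Psi_{i}(y,\zeta)=y\ \text{ otherwise}.
\end{align*}
Fix $r>0$ so small that $\Psi_{i}(y,\zeta)\in S'$ for $y\in U_{i}$, and that $\chi_{i}=1$ at all points within distance $lCr$ of $U_{i}'$.

Extend the maps $g_{\nu}$ of Lemma \ref{lemma:oscillation} continuously to $\hD$ with $|g_{\nu}|\leq1$.
The \emph{$i$-th move} is the homotopy
\begin{align*}
G_{t}=\Psi_{i}(G,t\chi g_{\nu}).
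\end{align*}
Here $\chi:P\times\hD\to[0,1]$ is a continuous function, chosen before $\nu$, which vanishes on $\Sigma\cup(P\times K)$ and equals $1$ on $(P\times bD)\cap\{\tau\circ G\leq\beta\}$.
It exists because $\tau\circ G>b'\geq\beta$ on $Q\times bD$.
The move is fixed on $P\times K$ and never decreases $\tau$.
It consists of admissible maps, since every value which changes lands in $S'\subset\{a'<\rho<b''\}$.
By Lemma \ref{lemma:tight}, it increases the defect by an arbitrarily small amount when $\nu$ is large.

Perform the moves $i=1,\ldots,l$ in succession, each on the result of the preceding one.
Consider a point of $P\times bD$ whose initial value lies in $U_{i}'$.
Just before the $i$-th move, its value lies in $\{\chi_{i}=1\}$.
Either $\tau$ already exceeds $\beta$ there, or the move increases $\tau$ by at least $cr^{2}\eta^{2}$.
This amount does not depend on the map.
After finitely many such rounds, we therefore have $\tau\circ G>\beta$ on $P\times bD$, and still $\tau\circ G>\alpha'$ on $P\times V$.

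Finally, choose $\beta'>\beta$ so close to $\beta$ that $\{\alpha'\leq\tau\leq\beta'\}\subset S'$ and that $\tau\circ G>\beta'$ on $P\times bD$ and on $\Sigma\cap(P\times V)$.
On $P\times V$, move the values with $\tau<\beta'$ along the gradient lines of $\tau$ to the level $\beta'$, and leave the other values fixed.
This homotopy is fixed on $P\times bD$, so it extends by the constant homotopy on $P\times\oD$ and does not change the defect.
\end{proof}

The next lemma replaces the general position argument which requires $2n\leq m$.

\begin{lemma}
\label{lemma:core}
Let $E\subset\{\rho\leq b'\}$ be a compact set which lies, in some coordinate chart of $Y$, in a real linear subspace of codimension at least $m$.
Then $\{\rho>c\}\leadsto\{\rho>c\}\setminus E$ for every $c\in\R$.
\end{lemma}

\begin{proof}
Let $G$ be admissible with $\rho\circ G>c$ on $P\times V$.
Give $Z=P\times bD$ a piecewise linear structure and $P\times V=Z\times[0,1]$ the product structure.
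The compact set $G^{-1}(E)\cap(P\times V)$ is disjoint from $\Sigma$.
Let $N$ be a compact polyhedral neighborhood of it in $P\times V$ which is disjoint from $\Sigma$ and is mapped by $G$ into the chart.
Approximate $G|_{N}$ by a piecewise linear map in general position with respect to the linear subspace, and extend this perturbation to $P\times\hD$ with support off $\Sigma$.
A sufficiently small perturbation is reached through admissible maps, changes the defect as little as we like, keeps $P\times V$ in $\{\rho>c\}$, and creates no point of $G^{-1}(E)$ in $(P\times V)\setminus N$.

We may thus assume that $G^{-1}(E)\cap(P\times V)$ lies in a compact polyhedron of codimension at least $m$ which is disjoint from $\Sigma$.
Its projection $A\subset Z$ has codimension at least $m-1\geq n$, so $A$ is thin.
Choose $s_{1}\in(0,1)$ with $G(Z\times[s_{1},1])\cap E=\emptyset$, and choose an inner collar $bD\times[-1,0]\subset\oD\setminus K$.
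Then $Z\times[-1,1]\subset P\times\hD$.
Let $\chi:[-1,1]\to[0,1]$ be continuous with $\chi(\pm1)=0$ and $\chi=1$ on $[0,s_{1}]$.

Take $h_{t}$ and $\psi$ from Lemma \ref{lemma:peak}, and define $\Theta_{t}:Z\times[-1,1]\to Z\times[-1,1]$ by
\begin{align*}
\Theta_{t}(z,s)=\begin{cases}
\left(h_{t\chi(s)}(z),\ s+(1+s)\,ts_{1}\psi(z,s)\right)&\text{if }s\leq0,\\
\left(h_{t\chi(s)}(z),\ \max\{s,\,ts_{1}\psi(z,0)\}\right)&\text{if }s\geq0.
\end{cases}
\end{align*}
This map is the identity for $t=0$, for $s=\pm1$, and over $Q$.
It maps $Z\times[0,1]$ into itself.
Extend it by the identity to $P\times\hD$, and set $G_{t}=G\circ\Theta_{t}$.
These maps are admissible, agree with $G$ on $P\times K$, and send $P\times V$ into $\{\rho>c\}$.

We check that $G_{1}(z,s)\notin E$ for $s\geq0$.
For $s\geq s_{1}$ this follows from the choice of $s_{1}$.
If $0\leq s\leq s_{1}$ and $G_{1}(z,s)\in E$, then $h_{1}(z)\in A$, and so $\psi(z,0)=1$.
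But then $G_{1}(z,s)=G(h_{1}(z),s_{1})\notin E$, a contradiction.

It remains to estimate the defect.
Define a continuous map $\Phi:P\times\oD\times[0,1]\to Y$ by $\Phi((z,s),t)=G(z,s+(1+s)s_{1}t)$ on the inner collar and by $\Phi(\cdot,t)=G$ elsewhere.
It does not depend on $h_{t}$ or $\psi$.
As the number $\varepsilon$ in Lemma \ref{lemma:peak} tends to $0$, the difference $G_{1}-\Phi(\cdot,\psi)$ tends to $0$ uniformly on $P\times\oD$, by the uniform continuity of $G$.
Moreover, $[\Phi(\cdot,\psi)-G]\to0$ by Lemma \ref{lemma:tight} with $\Delta=[0,1]$.
Hence $\dft(G_{1}-G)\to0$.
\end{proof}

Once the boundary is off the core, we can continue with a modified function which has no critical points there.
This construction is due to Forstneri\v{c} \cite[Lemma 6.7]{F03} and was used for proper maps in \cite{DF}.
We include the form which we need.

\begin{lemma}
\label{lemma:handle}
Consider a critical point of $\rho$ with normal form \eqref{equation:normal}.
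For every sufficiently small $c>0$, there are $t_{0}\in(0,c)$ and a continuous function $\tau$ on $Y$ with $\rho\leq\tau\leq\rho+c$ such that
\begin{enumerate}
\item $\{\rho>v-t_{0}\}\setminus E\subset\{\tau>v\}$, where $E=\{q=0,\ |x'|^{2}\leq t_{0}\}$, and
\item $\tau$ is smooth, strongly plurisubharmonic and without critical points near the set $\{v<\tau\leq v+2c\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be so small that $U=\{|x'|^{2}\leq c,\ q\leq4c\}$ is a compact subset of the chart and that $\{v-c\leq\rho\leq v+3c\}$ contains no other critical point.
Choose $\lambda>1$ with $\lambda\leq\lambda_{j}$ for $j\leq d$.
For small $t_{0}$, there is a smooth function $h$ on $[0,\infty)$ with
\begin{align*}
h=0\ \text{on }[0,t_{0}],\quad h'=1\ \text{on }[c/2,\infty),\quad0\leq h'\leq1,\quad h'(t)+2th''(t)<\lambda.
\end{align*}
Indeed, it suffices to let $h'$ increase slowly as a function of $\log t$.
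Put $t_{1}=c-h(c)\in[t_{0},c]$.
On $\{\rho\leq v+5c/2\}$, define
\begin{align*}
\tau=v+q-h(|x'|^{2})\ \text{ in }U,\qquad\tau=\rho+t_{1}\ \text{ outside }U.
\end{align*}
The two formulas agree near the part of $bU$ which meets this set.
Extend $\tau$ continuously to $Y$ with $0\leq\tau-\rho\leq c$.

The real Hessian of $h(|x'|^{2})$ has eigenvalues $2h'$ and $2h'+4|x'|^{2}h''$, which are less than $2\lambda$.
Hence $\tau$ is strongly plurisubharmonic on $\{\rho<v+5c/2\}$.
Its critical points in $U$ satisfy $q=0$, and therefore $\tau\leq v$.
This proves (2).
At a point where $\tau\leq v$, either we are in $U$ with $|x'|^{2}\leq t_{0}$, in which case $q=0$, or we have $\tau-\rho\geq t_{0}$, in which case $\rho\leq v-t_{0}$.
This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:boundary}]
For each of the finitely many critical values $v\in(a',b')$, apply Lemma \ref{lemma:handle} with $c$ so small that the intervals $[v-c,v+3c]$ are disjoint and lie in $(a',b')$.
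The set $E$ lies in $\{x''=0,\ y=0\}$, which has codimension at least $m$.
Lemmas \ref{lemma:core} and \ref{lemma:noncritical} give
\begin{align*}
\{\rho>v-t_{0}\}\leadsto\{\rho>v-t_{0}\}\setminus E\subset\{\tau>v\}\leadsto\{\tau>v+2c\}\subset\{\rho>v+c\}.
\end{align*}
Between these critical levels, we apply Lemma \ref{lemma:noncritical} with $\tau=\rho$.
We conclude that $\{\rho>a'\}\leadsto\{\rho>b'\}$.

The map $F$ is admissible and has defect $0$.
Thus, for any $\varepsilon>0$, there is a homotopy of admissible maps, $\varepsilon$-close to $F$ on $P\times K$, from $F$ to a map $G$ with $\dft(G)<\varepsilon$ and $\rho\circ G>b'$ on $P\times V$.
By a partition of unity on $P$, we find a continuous map $\widetilde G:P\times\oD\to\C^{M}$, holomorphic on $P\times D$, with $|\widetilde G-G|<\varepsilon$.
Using $F$ itself for parameters near $Q$, we arrange that $\widetilde G=G$ on $Q\times\oD$.
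Extend $\widetilde G-G$ to a continuous map $w:P\times\hD\to\C^{M}$ with $|w|<\varepsilon$ and $w=0$ on $\Sigma$, and append the homotopy $\pi(G+tw)$.
Its final map is holomorphic on $P\times D$.

The values of $G$ lie in the compact set $\{\rho\leq b''\}$, and the numbers $a'$, $b'$ and $b''$ do not depend on $\varepsilon$.
For small $\varepsilon$, this last homotopy is therefore well defined, moves values by $O(\varepsilon)$, and preserves the inequalities with $a$ and $b$ in place of $a'$ and $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Since $F_{0}$ is proper, the set $F_{0}(P\times(X\setminus K^{\circ}))$ is closed.
Choose an adapted $\rho$ which is positive on this set and negative on $L$.
Let $\phi$ be a smooth strongly plurisubharmonic exhaustion function on $X$.
Starting from $K_{0}=K$ and $F^{0}=F_{0}$, we construct compact $\cO(X)$-convex sets $K_{j}$ exhausting $X$ and proper maps $F^{j}:P\times X\to Y$ such that $F^{j}$ is holomorphic on $P\times\Op K_{j}$, equals $F_{0}$ on $Q\times X$, and satisfies
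\begin{align}
\label{equation:induction}
\rho\circ F^{j}>j\quad\text{on }P\times(X\setminus K_{j}^{\circ}).
\end{align}

Suppose that $K_{j}$ and $F^{j}$ are given.
Choose a regular value $r>j+1$ of $\phi$ so large that $D=\{\phi<r\}$ contains $K_{j}$ and that $\rho\circ F^{j}>j+1$ on $P\times(X\setminus D)$.
Identify $\hD$ with $\{\phi\leq r'\}$ for some $r'$ slightly larger than $r$.
Apply Lemma \ref{lemma:extension} to $F^{j}$, with $K_{j}$, $\{\rho\leq j\}$ and $\oD$ in the roles of $K$, $L$ and $K'$.
Multiply the time parameter of the resulting homotopy by a cutoff function which equals $1$ near $\oD$ and is supported in the interior of $\hD$.
The final map is holomorphic on $P\times D$, satisfies \eqref{equation:induction}, and agrees with $F^{j}$ on $\Sigma$.

Theorem \ref{theorem:boundary} now applies with $K_{j}$, $a=j$ and $b=j+1$.
It gives a further homotopy, which we extend by $F^{j}$ outside $P\times\hD$.
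Its final map $F^{j+1}$ is holomorphic on $P\times D$ and satisfies $\rho\circ F^{j+1}>j+1$ on $P\times(X\setminus D)$.
We take $K_{j+1}=\{\phi\leq r''\}$ with $r''<r$ sufficiently close to $r$.
This completes the induction.

The homotopy from $F^{j}$ to $F^{j+1}$ has compact support, is fixed on $Q\times X$, satisfies \eqref{equation:induction} throughout, and moves values on $P\times K_{j}$ by less than any prescribed $\varepsilon_{j}>0$.
Choose the $\varepsilon_{j}$ with arbitrarily small sum, and so small that the inequalities $\rho\circ F^{j}>i$ on $P\times(K_{j}\setminus K_{i}^{\circ})$, for $i<j$, persist along this homotopy.
Then $F^{j}$ converges locally uniformly to a map $F_{1}$ which is holomorphic on $P\times X$, and the concatenated homotopies form a homotopy $F_{t}$ satisfying (1) and (2).
From the $i$-th stage on, we have $\rho\circ F_{t}\geq i$ on $P\times(X\setminus K_{i}^{\circ})$.
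For $i=0$ this gives (3).
Since the first $i$ stages have compact support, it also shows that the whole homotopy is proper.
\end{proof}

\section{Applications}
\label{section:application}

We begin with the topological observation behind the existence results.

\begin{lemma}
\label{lemma:topology}
Let $\rho$ be an adapted function with regular value $0$ on a Stein manifold $Y$ of dimension $m$.
Let $W$ be a space with the homotopy type of a CW complex of dimension less than $m$.
Then every continuous map $f_{0}:W\to\{\rho>0\}$ extends to a homotopy $f_{t}:W\to\{\rho>0\}$ $(0\leq t<\infty)$ with $\inf_{W}\rho\circ f_{t}\to\infty$ as $t\to\infty$.
\end{lemma}

\begin{proof}
The critical points of $-\rho$ have index at least $m$.
By Morse theory, the pair $(\{\rho>c\},\{\rho>c'\})$ is therefore $(m-1)$-connected for regular values $c<c'$.
Hence every map $W\to\{\rho>c\}$ deforms within $\{\rho>c\}$ into $\{\rho>c'\}$.
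We concatenate such deformations along a sequence of regular values tending to infinity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:existence}]
Choose $\rho$ negative on $L$ and positive on $\overline{f(X)}$.
A Stein manifold of dimension $n$ has the homotopy type of a CW complex of dimension at most $n$, so Lemma \ref{lemma:topology} gives a homotopy $f_{t}$ with $f_{0}=f$.
Let $\lambda\geq0$ be a continuous exhaustion function on $X$ which vanishes near $K$.
The map $x\mapsto f_{\lambda(x)}(x)$ is proper, omits $L$, agrees with $f$ near $K$, and is homotopic to $f$.
Apply Theorem \ref{theorem:main} to it with $k=0$.
The resulting map omits $L$ on $X\setminus K^{\circ}$ by (3), and on $K$ by (2).
\end{proof}

For strongly pseudoconvex sources we prove a more precise form of Theorem \ref{theorem:domain}.
It shows that the only obstruction to keeping the boundary away from a given compact holomorphically convex set is topological.

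\begin{theorem}
\label{theorem:domain_precise}
Let $D$, $Y$ and $f$ be as in Theorem \ref{theorem:domain}.
Let $K\subset D$ be compact, and let $L\subset Y$ be a compact $\cO(Y)$-convex set with $f(\oD\setminus K^{\circ})\subset Y\setminus L$.
Then the following are equivalent.
\begin{enumerate}[\rm(a)]
\item The map $f|_{bD}$ extends to a proper continuous map $bD\times[0,\infty)\to Y$ which omits $L$.
\item There is a homotopy $f_{t}:D\to Y$ from $f|_{D}$ to a proper holomorphic map, as close as desired to $f$ on $K$, such that $f_{t}(D\setminus K^{\circ})\subset Y\setminus L$ for all $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (b), and choose an inner collar $bD\times[-1,0]$ disjoint from $K$.
To obtain (a), follow $f$ from $bD$ to $bD\times\{-1\}$, then follow $f_{t}$ on $bD\times\{-1\}$, and finally follow $f_{1}$ on $bD\times[-1,0)$.

Assume (a).
Then $f$ extends to a proper map $F^{0}$ on $W=\oD\cup(bD\times[0,\infty))$.
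Put $K_{0}=K$, and choose an adapted $\rho$ which is negative on $L$ and positive on $F^{0}(W\setminus K^{\circ})$.
Suppose that $F^{j}:W\to Y$ is proper, holomorphic on $D$, and satisfies $\rho\circ F^{j}>j$ on $W\setminus K_{j}^{\circ}$.
Take $T>0$ with $\rho\circ F^{j}>j+1$ on $bD\times[T,\infty)$.
Apply Theorem \ref{theorem:boundary} to $\hD=\oD\cup(bD\times[0,T])$ with $k=0$, $a=j$ and $b=j+1$.
We obtain a proper map $F^{j+1}$, holomorphic on $D$, with $\rho\circ F^{j+1}>j+1$ on $W\setminus K_{j+1}^{\circ}$ for every sufficiently large compact set $K_{j+1}\subset D$.
Choose the sets $K_{j}$ to exhaust $D$.
Passing to the limit on $D$ as in the proof of Theorem \ref{theorem:main} gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:domain}]
The space $\oD$ is homotopy equivalent to the Stein manifold $D$.
Apply Lemma \ref{lemma:topology} to $f$ with a positive adapted function, and restrict the homotopy to $bD$.
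This gives condition (a) of Theorem \ref{theorem:domain_precise} with $L=\emptyset$.
\end{proof}

The density property entered the proof of Theorem \ref{theorem:main} only through Lemma \ref{lemma:extension}.
In view of Remark \ref{remark:basic}, the same proof gives the following.

\begin{theorem}
\label{theorem:Oka_complements}
Let $Y$ be a Stein manifold such that $Y\setminus L$ is Oka for every compact $\cO(Y)$-convex set $L$, including the empty set.
Then Theorem \ref{theorem:main} with $k=0$ and Corollary \ref{corollary:existence} hold for $Y$.
\end{theorem}

\begin{proof}[Proof of Corollary \ref{corollary:group}]
The group has dimension $m\geq2$.
If it is not a torus, it has the density property \cite[Theorem 3]{KK}, and Corollary \ref{corollary:existence} applies.
For the torus, we use a theorem of Du, Guo, Wang and Xie \cite{DGWX}: if $L\subset(\C^{*})^{m}$ is compact and holomorphically convex, then the complement in $\C^{m}$ of its preimage under the universal covering is Oka.
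The Oka property descends along covering maps \cite[Proposition 5.6.3]{F17}, so Theorem \ref{theorem:Oka_complements} applies to $(\C^{*})^{m}$.

In particular, there is a proper holomorphic map $f:X\to(\C^{*})^{n+1}$.
The map $(\log|f_{1}|,\ldots,\log|f_{n+1}|)$ is proper and pluriharmonic.
\end{proof}

The dimension $n+1$ is optimal here as well.
A pluriharmonic map $\C^{n}\to\R^{n}$ is the real part of an entire map $f:\C^{n}\to\C^{n}$.
If $\re f$ were proper, then $f$ would be proper and hence surjective, so the zero set of $\re f$ would be unbounded.

Corollary \ref{corollary:weak} reduces the homotopy theory of proper holomorphic maps to topology.
Here is an example.

\begin{corollary}
Let $X$ be a Stein manifold of dimension $n<m$.
Then the space of proper holomorphic maps $X\to\C^{m}$ is $(2m-2n-2)$-connected.
In particular, any two such maps are joined by a proper homotopy of holomorphic maps.
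\end{corollary}

\begin{proof}
By Theorem \ref{theorem:main}, it suffices to extend a proper map $F:Q\times X\to\C^{m}$ to a proper continuous map on $P\times X$ when $k\leq2m-2n-1$.
Choose a compact smoothly bounded domain $X_{0}\subset X$ such that $F$ has no zeros on $Q\times X_{1}$, where $X_{1}=X\setminus X_{0}^{\circ}$.
Since $P\times X_{1}$ has dimension at most $2m-1$, the map $F/|F|:Q\times X_{1}\to S^{2m-1}$ extends to $P\times X_{1}$.
The function $|F|$ extends to a positive proper function on $P\times X_{1}$, by radial interpolation with a positive exhaustion function of $X$.
Multiply these extensions, and extend the result over $P\times X_{0}$ by the Tietze theorem.
\end{proof}

Our definition of the defect uses an embedding of $Y$ in a Euclidean space, whereas the results of \cite{DF} also cover targets which are not Stein.
This suggests the following question, which we do not address.

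\begin{question}
Does Theorem \ref{theorem:boundary} hold for an arbitrary complex manifold $Y$ and a Morse exhaustion function $\rho$ whose Levi form has at least $n+1$ positive eigenvalues at every point of $\{\rho\geq a\}$?
\end{question}

\end{document}
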